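\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\tM}{\widetilde{\mathbf{M}}}
\newcommand{\hM}{\widehat{\mathbf{M}}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bDel}{\mathbf{\Delta}}
\newcommand{\IL}{I_{\mathsf{L}}}
\newcommand{\IR}{I_{\mathsf{R}}}
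\newcommand{\Vacc}{V_{\mathrm{acc}}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert_\infty}

\title{Hitting Sets with Optimal Error Dependence\\ for Regular Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bogdanov, Hoza, Prakriya and Pyne (CCC 2022) constructed a hitting set generator (HSG) with threshold $\eps$ for regular read-once branching programs (ROBPs) of length $n$ and width $w$, with seed length
$$\tilde{O}\big(\log(n)\big(\sqrt{\log(1/\eps)}+\log(w)\big)+\log(1/\eps)\big).$$
Later works upgraded it to a weighted pseudorandom generator and removed lower-order factors, but the term $\log(n)\sqrt{\log(1/\eps)}$ survived in all of them.

In this work we remove that term for hitting sets. We prove two results about regular ROBPs.
\begin{itemize}
\item There is an explicit HSG with threshold $\eps$ and seed length
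$$O(\log(n)\log(w)+\log(1/\eps)).$$
For polylogarithmic width and $\eps=1/\poly(n)$, this brings the seed length down from $O(\log^{3/2}(n))$ to $O(\log(n)\log\log(n))$.
\item Given only oracle access to the program, a deterministic algorithm can estimate its expectation within $\pm\eps$ in time $n^{O(\log w)}\cdot\poly(1/\eps)$, and can compute it exactly in time $n^{O(\log w)}\cdot 2^{O(w)}$.
\end{itemize}
We build on the recursive error reduction of Chattopadhyay and Liao (ITCS 2024), in which the error on every interval of a binary recursion stays proportional to the weight of that interval. Previous constructions spend $\log(n)$ bits on the position of each correction. We show that the same invariant lets us apply a correction at \emph{all} positions of one level of the recursion at once, so that its position never has to be specified.
\end{abstract}

\section{Introduction}

A basic goal of space-bounded derandomization is to write down a short list of inputs such that every small program with noticeable acceptance probability accepts one of them. The programs in question are standard-order read-once branching programs (ROBPs), and the list is the image of a hitting set generator (HSG).

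\begin{definition}[ROBPs]
A ROBP $B$ of length $n$ and width $w$ consists of functions $B_1,\ldots,B_n:[w]\times\bits\to[w]$, a start state $v_0\in[w]$ and a set $\Vacc\subseteq[w]$. On input $x\in\bits^n$ it starts at $v_0$, and in \emph{step} $i$ it moves from its current state $u$ to $B_i(u,x_i)$. We set $B(x)=1$ if the last state is in $\Vacc$, and $B(x)=0$ otherwise. We write $\E[B]$ for the expectation on a uniform input.
\end{definition}

\begin{remark}
We also think of $B$ as a graph with \emph{layers} $0,\ldots,n$, each a copy of $[w]$. Step $i$ contributes $2w$ edges, one from $u$ in layer $i-1$ to $B_i(u,\sigma)$ in layer $i$ for every $u\in[w]$ and $\sigma\in\bits$.
\end{remark}

\begin{definition}[HSGs]
Let $0\le\eps<1$. A function $G:\bits^d\to\bits^n$ is an $\eps$-HSG for a class of programs if every $B$ in the class with $\E[B]>\eps$ accepts some output of $G$. We call $\eps$ the \emph{threshold} and $d$ the \emph{seed length}. The generator is \emph{explicit} if it is computable in space $O(d)$.
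\end{definition}

A random function with seed length $O(\log(nw/\eps))$ is an $\eps$-HSG for ROBPs. Nisan's explicit pseudorandom generator (PRG) \cite{Nis92} achieves $O(\log(n)\log(nw/\eps))$. A proof of $\mathbf{BPL}=\mathbf{L}$ was recently announced \cite{Ope26}. That statement concerns algorithms that can read the description of the program, and the problem of constructing optimal explicit generators remains open (see the discussion in \cite{CDG26}).

\subsection{Small thresholds}
In Nisan's seed length, $\log(1/\eps)$ is multiplied by $\log(n)$. Braverman, Cohen and Garg \cite{BCG20} were the first to separate the two, up to lower-order factors. They did so by constructing a \emph{weighted} PRG (WPRG), that is, a generator whose outputs carry real weights such that the weighted average of $B$ is within $\eps$ of $\E[B]$. Every such generator is an $\eps$-HSG. Hoza and Zuckerman \cite{HZ20} then gave a direct construction of an HSG with seed length
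\begin{equation}\label{eq:HZ}
O(\log(n)\log(nw)+\log(1/\eps)),
\end{equation}
and a sequence of works \cite{CL20,CDRST21,PV21,Hoz21} reached the same bound for WPRGs. For general ROBPs, then, a small threshold costs only an additive $O(\log(1/\eps))$ bits on top of Nisan's seed length for constant error.

\subsection{Regular branching programs}
Much better generators are known at constant error when the program is narrow and regular.

\begin{definition}[Regular ROBPs]
A ROBP is \emph{regular} if every state in layers $1,\ldots,n$ has exactly two incoming edges.
\end{definition}

This class contains the \emph{permutation} ROBPs, in which each map $B_i(\cdot,\sigma)$ is a bijection. It also captures the general problem once the width is large: Lee, Pyne and Vadhan \cite{LPV23} showed that every ROBP is equivalent to a regular one of width $O(nw)$.

Braverman, Rao, Raz and Yehudayoff \cite{BRRY14} proved that regular ROBPs have small \emph{weight}, and deduced a PRG with seed length $O(\log(n)(\log\log(n)+\log(w/\eps)))$. They also showed that the strings with fewer than $w$ ones form a $0$-HSG, with seed length $O(w\log(n))$. For permutation ROBPs, Cohen, Doron and Goldgraber \cite{CDG26} recently obtained a PRG with seed length $O(\log(n)\log(w/\eps))$.

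\subsection{Error reduction for regular branching programs}\label{subsec:previous}
In view of \eqref{eq:HZ}, one would like a small threshold to cost only an additive $O(\log(1/\eps))$ in the regular case as well. Bogdanov, Hoza, Prakriya and Pyne \cite{BHPP22} went part of the way. Their HSG has seed length $\tilde{O}(\log(n)(\sqrt{\log(1/\eps)}+\log(w))+\log(1/\eps))$. Chen, Hoza, Lyu, Tal and Wu \cite{CHLTW23} obtained a WPRG with these parameters, and Chattopadhyay and Liao \cite{CL24} gave a second proof by a binary recursion. To our knowledge, the best bound to date is due independently to Cheng and Wu and to Chen and Ta-Shma.

\begin{theorem}[\cite{CW26a,CT25}]\label{thm:previous}
There is an explicit $\eps$-WPRG, and hence an explicit $\eps$-HSG, for regular ROBPs with seed length
$$O\Big(\log(n)\big(\log(w)+\log\log(n)+\sqrt{\log(1/\eps)}\big)+\log(1/\eps)\Big).$$
\end{theorem}

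The square root has the same origin in all of these works. They start from a base generator with error $\gamma$, which costs $\log(n)\log(1/\gamma)$ bits, and correct it at about $\log(1/\eps)/\log(1/\gamma)$ positions. Each position costs $\log(n)$ bits to name. No choice of $\gamma$ brings the sum of the two costs below $\log(n)\sqrt{\log(1/\eps)}$. This leaves open whether regular ROBPs can be hit with an additive dependence on $\log(1/\eps)$ without giving up the savings of \cite{BRRY14}.

\subsection{Our contribution}
We show that they can.

\begin{theorem}\label{thm:HSG}
For all $n,w\ge2$ and $0\le\eps<1$, there is an explicit $\eps$-HSG for regular ROBPs of length $n$ and width $w$ with seed length
$$O\big(\log(n)\log(w)+\min\{\log(1/\eps),\,w\}\big).$$
\end{theorem}

Compared with Theorem~\ref{thm:previous}, both the $\sqrt{\log(1/\eps)}$ term and the $\log\log(n)$ term are gone. For example, take $\log(n)\le w\le\poly\log(n)$ and $\eps=1/\poly(n)$. The best previous seed length was $O(\log^{3/2}(n))$, even for permutation ROBPs. Ours is $O(\log(n)\log\log(n))$, within a $\log\log(n)$ factor of optimal.

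The additive term in Theorem~\ref{thm:HSG} is necessary whenever it is at most $n$ (Appendix~\ref{appendix:lower}). An asymptotic improvement of the first term at $w=\poly(n)$ would, by \cite{LPV23}, give an HSG with seed length $o(\log^2(n))$ for general ROBPs of polynomial width.

Taking $\eps=0$ gives a single set that hits every satisfiable regular program.

\begin{corollary}\label{cor:zero}
There is an explicit $0$-HSG for regular ROBPs with seed length $O(\log(n)\log(w)+w)$. This is optimal up to a constant factor for $\log(n)\log\log(n)\le w\le n$.
\end{corollary}

The earlier bounds for this task were $O(w\log(n))$ \cite{BRRY14} and $O(\log(n)(\sqrt{w}+\log\log(n))+w)$, the latter from Theorem~\ref{thm:previous} with $\eps=2^{-w}$. They reach $O(w)$ only when $w=\Omega(\log^2(n))$.

A WPRG also estimates $\E[B]$ from queries to $B$, which an HSG does not obviously do. Our second result recovers this application with the improved parameters.

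\begin{theorem}\label{thm:black-box}
There is a deterministic algorithm that, given $n,w\ge2$, $0\le\eps<1$, and oracle access to the function computed by a regular ROBP $B$ of length $n$ and width $w$, outputs a number in $\E[B]\pm\eps$. Its running time, and hence its number of queries, is
$$n^{O(\log w)}\cdot\min\{1/\eps,\,2^w\}^{O(1)}.$$
\end{theorem}

For polylogarithmic width and $\eps=1/\poly(n)$ this is $n^{O(\log\log n)}$, whereas enumerating the seeds in Theorem~\ref{thm:previous} takes $n^{O(\sqrt{\log n})}$ queries.

Our analysis rests on the idea of \cite{CL24}: carry out error reduction along the binary recursion tree, and prove by induction that the error on each interval is proportional to its weight in the sense of \cite{BRRY14}. In \cite{CL24} this invariant is what allows a crude base generator. We use it to show that a correction meant for one interval does little total harm when it is applied to every interval of the same length. Such a correction needs no position, and costs $O(\log(w))$ bits instead of $O(\log(n))$.

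Several other ingredients come from earlier work. Hashing once per level goes back to \cite{Nis92}, and shrinking the alphabet with a sampler between levels is used in \cite{Arm98,CW26a,CW26b}. Cutting an accepting path into likely pieces is the method of \cite{HZ20,BHPP22}. What is new is the position-free correction, which we call a \emph{patch}, and its analysis.

\begin{remark}
We do not construct a WPRG with the seed length of Theorem~\ref{thm:HSG}, and we leave that problem open. The algorithm of Theorem~\ref{thm:black-box} is adaptive, and we make no claim about its space. Also, our improvement concerns $w=n^{o(1)}$. For wide programs, better bounds are known if $w$ is superpolynomial in $n$ \cite{HZ20}, if there is one accept state and $1/\eps$ is much smaller than $w$ \cite{BHPP22}, or if the program is a permutation ROBP \cite{CW26a}.
\end{remark}

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation, defines the generator and outlines its analysis. Theorem~\ref{thm:HSG} is proved in Section~\ref{sec:HSG}, and Theorem~\ref{thm:black-box} in Section~\ref{sec:black-box}. The appendices contain a variant of the weight bound of \cite{BRRY14} and the lower bound mentioned above.

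\section{General Setup and Proof Overview}\label{sec:prelim}

\paragraph{Notation.} Logarithms are in base $2$ unless indicated, $[n]=\{1,\ldots,n\}$, and $x\circ z$ is the concatenation of two strings. The $v$-th standard basis vector is $e_v$. For a matrix $\bM$, the norm $\norm{\bM}$ is the largest $\ell_1$ norm of a row. This norm is submultiplicative, bounds every entry, equals $1$ on stochastic matrices, and satisfies
\begin{equation}\label{eq:columns}
\norm{\bM}\le\sum_{v}\norm{\bM e_v}.
\end{equation}
Inequalities between matrices are entrywise. We assume that $n=2^L$ with $L\ge1$. In general one can append steps that keep the state unchanged, which preserves regularity, and truncate the output of the generator.

\subsection{ROBPs and matrices}
Fix a regular ROBP $B$ of length $n$ and width $w\ge2$. For $0\le\ell\le r\le n$, the \emph{interval} $I=(\ell,r)$ consists of the steps $\ell+1,\ldots,r$. For $x\in\bits^{r-\ell}$, let $\bM_I(x)$ be the $0/1$ matrix whose $[u,v]$ entry is $1$ exactly when $x$ leads from $u$ in layer $\ell$ to $v$ in layer $r$. Let $\bM_I=\bM_{\ell..r}$ be the average of $\bM_I(x)$ over all $x$. These matrices are stochastic, they multiply under concatenation of intervals, and $\bM_{\ell..\ell}$ is the identity.

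An interval is \emph{dyadic of height $t$} if it has the form $(j2^t,(j+1)2^t)$. If $t\ge1$, it has a left half $\IL$ and a right half $\IR$. The dyadic intervals thus form a binary tree with root $(0,n)$.

Let $A_i$ be the set of states in layer $i$ from which an accept state can be reached. The following observation underlies the hitting set of \cite{BRRY14}.

\begin{lemma}\label{lemma:support}
For every $i\in[n]$ we have $|A_{i-1}|\ge|A_i|$, and if equality holds then every edge leaving $A_{i-1}$ ends in $A_i$. Moreover, $\E[B]>0$ implies $\E[B]\ge2^{-(w-1)}$.
\end{lemma}
\begin{proof}
The $2|A_i|$ edges entering $A_i$ are among the $2|A_{i-1}|$ edges leaving $A_{i-1}$. This gives the first sentence. Suppose $\E[B]>0$, and let $p_i$ be the least probability of acceptance from a state of $A_i$. Then $p_n=1$ and $p_{i-1}\ge p_i/2$, and $p_{i-1}\ge p_i$ whenever $|A_{i-1}|=|A_i|$. Since $1\le|A_n|\le|A_0|\le w$, equality fails for at most $w-1$ steps.
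\end{proof}

\subsection{Recursion}\label{subsec:recursion}
The generator has three parameters: an alphabet size $D$, a density $\delta\le1/2$, and a budget $T\in\mathbb{N}$. Both $D$ and $1/\delta$ are powers of $2$, and $\delta D\ge1$. We call the elements of $[D]$ \emph{symbols}, and we divide them into $1/\delta$ consecutive \emph{slots} of $\delta D$ symbols each.

Let $\mathcal{H}$ be a pairwise independent family of functions $[D]\to[D]^2$. Concretely, identify $[D]^2$ with the field of size $D^2$ and $[D]$ with a subset of it, and take the maps $a\mapsto\alpha a+\beta$.

\begin{definition}
A \emph{rule} $R$ consists of a function $h\in\mathcal{H}$ and a list of $s\le1/(2\delta)$ pairs $\pi_1,\ldots,\pi_s\in[D]^2$, called \emph{patches}. It maps a symbol $a$ to
$$R(a):=\begin{cases}\pi_j&\text{if $a$ lies in slot $j$ for some $j\le s$,}\\ h(a)&\text{otherwise.}\end{cases}$$
\end{definition}

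Given rules $R_1,\ldots,R_L$, we define functions $g_t:[D]\to\bits^{2^t}$ by
\begin{equation}\label{eq:recursion}
g_0(a):=a\bmod2,\qquad g_t(a):=g_{t-1}(b)\circ g_{t-1}(c)\quad\text{where }(b,c)=R_t(a).
\end{equation}
A seed of the generator $G_{D,\delta,T}$ describes a symbol $a$ and rules $R_1,\ldots,R_L$ with at most $T$ patches in total. The output is $g_L(a)$. A malformed seed is mapped to $0^n$.

Write $h_t$ for the hash function of $R_t$, $s_t$ for its number of patches, and $\mu_t:=s_t\delta\le1/2$ for the fraction of symbols that it patches. For a dyadic interval $I$ of height $t$, define
$$\tM_I:=\E_{a\in[D]}[\bM_I(g_t(a))],\qquad\bDel_I:=\tM_I-\bM_I.$$
Then $\bDel_I=0$ when $t=0$. For $t\ge1$, let $\hM_I:=\tM_{\IL}\tM_{\IR}$. This is the average of $\bM_I(g_{t-1}(b)\circ g_{t-1}(c))$ over all pairs $(b,c)$. Let $\bS_I$ and $\bP_I$ be the averages of $\bM_I(g_t(a))$ over the unpatched and the patched symbols respectively.\footnote{If $s_t=0$, set $\bP_I:=\hM_I$. Its coefficient is then zero.} We have
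\begin{equation}\label{eq:mixture}
\tM_I=(1-\mu_t)\bS_I+\mu_t\bP_I.
\end{equation}
Subtracting $\bM_I=\bM_{\IL}\bM_{\IR}$ gives the identity that drives our induction.

\begin{fact}\label{fact:identity}
For every dyadic interval $I$ of height $t\ge1$,
$$\bDel_I=(1-\mu_t)(\bS_I-\hM_I)+\mu_t(\bP_I-\hM_I)+\tM_{\IL}\bDel_{\IR}+\bDel_{\IL}\bM_{\IR}.$$
\end{fact}

The analysis uses some terminology for the subtree spanned by a set of steps.

\begin{definition}\label{def:marked}
Let $Q\subseteq[n]$ be a nonempty set of steps. A dyadic interval is \emph{marked} if it contains a step of $Q$, and \emph{branching} if both of its halves are marked.
\end{definition}

The marked intervals form a tree with $|Q|$ leaves, so exactly $|Q|-1$ intervals are branching. Each height has at most $|Q|$ marked intervals.

\subsection{Proof overview}
We take $D$ and $1/\delta$ to be $\poly(w)$, so each level and each patch costs $O(\log(w))$ bits. Our task is to show that $O(\log(n)+\log_w(1/\eps))$ patches suffice.

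Suppose first that $\log(n)\le\poly(w)$. If $\E[B]>\eps$, then some accepting path can be cut at $O(1+\log_w(1/\eps))$ steps into pieces that are each crossed with probability $1/\poly(w)$. Mark these steps. For each marked interval, we follow the fraction of symbols whose strings connect the states of the path at the two ends of the interval.

Along a stretch of the marked tree with no branching, this fraction shrinks by only a $\poly(w)$ factor. The hash functions sample pairs accurately enough to keep it positive, and they do so whether the stretch turns left or right. At a branching interval two small fractions are multiplied, and repeated products would soon fall below the sampling error. Here we spend a patch. We pick one pair of symbols that works and assign a whole slot to it, which restores the fraction to $\delta$. Thus we pay for the branchings of the marked tree, but not for its shape.

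The difficulty is that a patch at height $t$ alters all $n/2^t$ intervals of that height. On all but one of them it inserts an arbitrary string with probability $\delta$. A union bound would force $\delta\le2^t/n$, and the patch would again cost about $\log(n)$ bits. However, an arbitrary string causes an error of at most the weight of its interval. As in \cite{CL24}, the last two terms of Fact~\ref{fact:identity} then add up in the same way as weights do. The total damage from a patch is therefore $\delta\cdot\poly(w)$, independently of $n$.

This damage is still larger than the fraction $\delta$ that we are trying to protect. We therefore use the weight bound only on unmarked intervals. On marked intervals we simply drop the nonnegative term $\mu_t\bP_I$ from \eqref{eq:mixture}, so that other patches cost us a factor $1-\mu_t$ and no additive error. This is where it matters that we want a hitting set.

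When $w$ is tiny compared with $\log(n)$, sampling errors would build up over the $\log(n)$ levels. In that case we use Lemma~\ref{lemma:support} in place of weights, and we renew the patches periodically.

\subsection{Small-space computation}
Before the formal proofs, we record the cost of the generator.

\begin{lemma}\label{lemma:seed}
The generator $G_{D,\delta,T}$ is explicit and has seed length $O((L+T)\log(D))$.
\end{lemma}
\begin{proof}
Encode a rule by the $4\log(D)$ bits of its hash function, followed by its patches, each preceded by the bit $1$, and then by the bit $0$. Together with the symbol $a$, and after padding, this takes $O((L+T)\log(D))$ bits. To compute output bit $i$, start from $a$. For $t=L,\ldots,1$, apply $R_t$ to the current symbol, and keep the first or the second coordinate according to the $t$-th least significant bit of $i-1$. Output the parity of the last symbol. We store only $i$, a pointer into the seed, a few counters, and $O(\log(D))$ bits for the current symbol and the field arithmetic.
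\end{proof}

\section{HSG for Regular ROBPs}\label{sec:HSG}

We use the weight of \cite{BRRY14}, together with a truncated version that measures the program at a small scale.

\begin{definition}
Let $I=(\ell,r)$, $y\in[0,1]^w$ and $0<\tau\le1$. Write $y_i:=\bM_{i..r}\,y$. Define
$$W_\tau(I,y):=\sum_{i=\ell+1}^{r}\sum_{u\in[w]}\sum_{\sigma\in\bits}\Big|\min\{y_{i-1}[u],\tau\}-\min\{y_i[B_i(u,\sigma)],\tau\}\Big|.$$
The \emph{weight} of $I$ on $y$ is $W(I,y):=W_1(I,y)$.
\end{definition}

\begin{fact}\label{fact:weight}
Let $y\in[0,1]^w$.
\begin{enumerate}
\item If $I$ has halves $\IL,\IR$, then $W(I,y)=W(\IL,\bM_{\IR}y)+W(\IR,y)$.
\item For every string $x$ of the appropriate length, $\norm{(\bM_I(x)-\bM_I)y}\le W(I,y)$.
\end{enumerate}
\end{fact}
\noindent
The first part splits the defining sum. For the second, if $x$ leads from $u$ to $v$, then the $u$-th entry in question is $y_r[v]-y_\ell[u]$, which telescopes along the path.

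The case $\tau=1$ of the next lemma is the weight bound of \cite{BRRY14}. We prove the lemma in Appendix~\ref{appendix:weight} by adapting their potential argument.

\begin{lemma}\label{lemma:weight-bound}
For every interval $I$, every $y\in[0,1]^w$ and every $0<\tau\le1$, we have $W_\tau(I,y)\le4w^2\tau$.
\end{lemma}

We now bound the damage done by patches. Call a random choice of rules \emph{admissible} if
\begin{itemize}
\item the numbers $s_1,\ldots,s_L$ are fixed in advance,
\item the functions $h_1,\ldots,h_L$ are independent and uniform in $\mathcal{H}$, and
\item the patches of $R_t$ are determined by $h_1,\ldots,h_{t-1}$.
\end{itemize}
The patches may otherwise be arbitrary. Set $\lambda:=w\sqrt{2/D}$.

\begin{lemma}\label{lemma:sampling}
Choose the rules admissibly. For every dyadic interval $I$ of positive height and every $y\in[0,1]^w$,
$$\E\norm{(\bS_I-\hM_I)y}\le\lambda\cdot\min\{W(I,y),1\}.$$
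In particular, $\E\norm{\bS_I-\hM_I}\le w\lambda$.
\end{lemma}
\begin{proof}
Let $t$ be the height of $I$, and condition on $h_1,\ldots,h_{t-1}$. This fixes $g_{t-1}$ and $\hM_I$. Fix a state $u$. As $a$ ranges over the unpatched symbols, of which there are at least $D/2$, the variables $(\bM_I(g_t(a))y)[u]$ are pairwise independent, and each has mean $(\hM_Iy)[u]$. By Fact~\ref{fact:weight}, each lies within $\beta:=\min\{W(I,y),1\}$ of the constant $(\bM_Iy)[u]$, so its variance is at most $\beta^2$. Their average $(\bS_Iy)[u]$ therefore has standard deviation at most $\beta\sqrt{2/D}$. Summing over $u$ proves the first claim, and the second follows from \eqref{eq:columns}.
\end{proof}

The following is our counterpart of the weight approximation lemma of \cite{CL24}.

\begin{lemma}\label{lemma:approx}
Choose the rules admissibly, and let $\gamma_t:=t\lambda+2(\mu_1+\cdots+\mu_t)$. For every dyadic interval $I$ of height $t$ and every $y\in[0,1]^w$,
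$$\E\norm{\bDel_Iy}\le\gamma_t\cdot W(I,y).$$
In particular, $\E\norm{\bDel_I}\le4w^3\gamma_L$.
\end{lemma}
\begin{proof}
We use induction on $t$. For $t=0$ we have $\bDel_I=0$. Let $t\ge1$. Both $\bP_I$ and $\hM_I$ are averages of matrices $\bM_I(x)$, so Fact~\ref{fact:weight} gives $\norm{(\bP_I-\hM_I)y}\le2W(I,y)$, whatever the patches are. The matrix $\tM_{\IL}$ is always stochastic, and the vector $\bM_{\IR}y\in[0,1]^w$ does not depend on the rules. By Fact~\ref{fact:identity}, Lemma~\ref{lemma:sampling} and the induction hypothesis,
\begin{align*}
\E\norm{\bDel_Iy}
&\le\E\norm{(\bS_I-\hM_I)y}+2\mu_tW(I,y)+\E\norm{\bDel_{\IR}y}+\E\norm{\bDel_{\IL}\bM_{\IR}y}\\
&\le(\lambda+2\mu_t)W(I,y)+\gamma_{t-1}\big(W(\IR,y)+W(\IL,\bM_{\IR}y)\big)\\
&=\gamma_tW(I,y).
\end{align*}
The last claim follows from \eqref{eq:columns} and Lemma~\ref{lemma:weight-bound}.
\end{proof}

\subsection{Choosing a path}
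Next we choose the accepting path that the generator will follow. The first lemma finds a state that is easy to reach and multiplies the chance of success by $w$. Lemmas of this kind are the basis of \cite{HZ20,BHPP22}, and we give a short proof of the version we need.

\begin{lemma}\label{lemma:milestone}
Let $u$ be a state in layer $\ell$ and $v^*$ a state in layer $n$, and suppose that $p:=\bM_{\ell..n}[u,v^*]$ satisfies $0<p\le1/(2w)$. Then there is a state $v$ in some layer $i>\ell$ such that
$$\bM_{\ell..i}[u,v]\ge\frac{1}{32w^3}\qquad\text{and}\qquad\bM_{i..n}[v,v^*]\ge wp.$$
\end{lemma}
\begin{proof}
Let $y_i:=\bM_{i..n}e_{v^*}$ and $\tau:=2wp\le1$. Say that an edge from $v'$ to $v$ in a step $i>\ell$ \emph{crosses} a number $\theta$ if $y_{i-1}[v']<\theta\le y_i[v]$. The numbers in $(wp,\tau]$ that an edge crosses form a set whose length is at most the contribution of that edge to $W_\tau((\ell,n),e_{v^*})$. By Lemma~\ref{lemma:weight-bound} and averaging, some $\theta\in(wp,\tau]$ is crossed by at most $4w^2\tau/(wp)=8w^2$ edges. Let $F$ be the set of heads $(i,v)$ of these edges.

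Since $y_\ell[u]=p<\theta\le1=y_n[v^*]$, every path from $u$ to $v^*$ visits $F$. A union bound gives
$$p\le\sum_{(i,v)\in F}\bM_{\ell..i}[u,v]\cdot y_i[v].$$
For a crossing edge from $v'$ to $v$ we have $wp<\theta\le y_i[v]\le2y_{i-1}[v']<2\theta\le4wp$. Hence some $(i,v)\in F$ satisfies $\bM_{\ell..i}[u,v]\ge p/(8w^2\cdot4wp)$, and it also satisfies $y_i[v]\ge wp$.
\end{proof}

We need the pieces of the path to fit the recursion tree. Fix a nonempty set $Q$ of steps, as in Definition~\ref{def:marked}. A \emph{top} is either the root or a half of a branching interval. There are $2|Q|-1$ tops, and all of them are marked. Start from a top $I=(\ell,r)$, and pass to the marked half for as long as exactly one half is marked. This ends at an interval $C=(\ell',r')$, possibly $I$ itself, that is either branching or a single step of $Q$. We call $C$ the \emph{core} of $I$, and we call the possibly empty intervals $(\ell,\ell')$ and $(r',r)$ the \emph{gaps} of $I$. No gap contains a step of $Q$. Set
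$$\rho:=\frac{1}{256w^5}.$$

\begin{lemma}\label{lemma:path}
Suppose $\E[B]>\eps\ge2^{-w}$. Then there are a nonempty set $Q$ with $|Q|\le\log_w(1/\eps)+2\le2w$ and a path $v_0,v_1,\ldots,v_n$ from the start state to an accept state such that $\bM_{i..i'}[v_i,v_{i'}]\ge\rho$ for every gap $(i,i')$.
\end{lemma}
\begin{proof}
Pick an accept state $v^*$ with $\bM_{0..n}[v_0,v^*]>\eps/w$, and set $(i_0,u_0):=(0,v_0)$. Given $(i_{j-1},u_{j-1})$ with $i_{j-1}<n$, let $p$ be the probability of reaching $v^*$ from this state. If $p\le1/(2w)$, let $(i_j,u_j)$ be the layer and state given by Lemma~\ref{lemma:milestone}. Otherwise let $(i_j,u_j):=(n,v^*)$. The layers strictly increase and $v^*$ remains reachable, so the process ends with $(i_m,u_m)=(n,v^*)$. For every $j\in[m]$,
\begin{equation}\label{eq:segments}
\bM_{i_{j-1}..i_j}[u_{j-1},u_j]\ge\frac1{32w^3}.
\end{equation}
Every round but possibly the last multiplies $p$ by at least $w$. Thus $m-1\le\log_w(w/\eps)$, and $m\le\log_w(1/\eps)+2\le w+2\le2w$. Let $Q:=\{i_1,\ldots,i_m\}$.

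Choose the path at random. Between layers $i_{j-1}$ and $i_j$, use a random walk from $u_{j-1}$ conditioned on ending at $u_j$. An empty gap satisfies the claim trivially. A nonempty gap $(i,i')$ contains no step of $Q$, so $i_{j-1}\le i<i'\le i_j$ for some $j$. For the unconditioned walk from $u_{j-1}$, the event $\bM_{i..i'}[v_i,v_{i'}]<\rho$ has probability at most $w\rho$, because given $v_i$ it is a union of at most $w$ outcomes of probability less than $\rho$. By \eqref{eq:segments}, its probability for the conditioned walk is at most $32w^4\rho=1/(8w)$. There are at most $2(2m-1)<8w$ gaps, so some path avoids all of these events.
\end{proof}

\subsection{Choosing the patches}
We can now prove that one patch per branching interval is enough.

\begin{lemma}[main]\label{lemma:main}
Suppose $L\le w^3$ and $2^{-w}\le\eps<1$. Let $\delta$ be the largest power of $2$, and $D$ the least power of $2$, such that
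$$\delta\le\frac{\rho}{512w^8}\qquad\text{and}\qquad\lambda=w\sqrt{2/D}\le\frac{\delta\rho^2}{64w^5}.$$
Let $T:=\lfloor\log_w(1/\eps)\rfloor+1$. Then $D=w^{O(1)}$, and $G_{D,\delta,T}$ is an $\eps$-HSG for regular ROBPs of length $n$ and width $w$.
\end{lemma}
\begin{proof}
It is clear from the definitions that $1/\delta\le D\le w^{O(1)}$. Suppose $\E[B]>\eps$, and take $Q$ and $v_0,\ldots,v_n$ from Lemma~\ref{lemma:path}.

\medskip\noindent\emph{The rules.}
Choose $h_1,\ldots,h_L$ independently and uniformly. The rule $R_t$ gets one patch for each branching interval $(\ell,r)$ of height $t$. This patch is the first pair $(b,c)$ such that $g_{t-1}(b)\circ g_{t-1}(c)$ leads from $v_\ell$ to $v_r$, or $(1,1)$ if there is no such pair. The total number of patches is $|Q|-1\le T$, and
\begin{equation}\label{eq:mu}
\mu_1+\cdots+\mu_L\le2w\delta\le1/2.
\end{equation}
So the rules are well formed, and the choice is admissible.

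Let $Z_1$ be the sum of $\norm{\bS_I-\hM_I}$ over all marked intervals $I$ of positive height. Let $Z_2$ be the sum of $\norm{\bDel_J}$ over all unmarked halves $J$ of marked intervals. Each sum has at most $|Q|L\le2w^4$ terms. By Lemmas~\ref{lemma:sampling} and~\ref{lemma:approx},
\begin{align*}
\E[Z_1]&\le2w^5\lambda\le\delta\rho^2/32,\\
\E[Z_2]&\le2w^4\cdot4w^3(L\lambda+4w\delta)\le8w^{10}\lambda+32w^8\delta\le\rho/16+\rho/16.
\end{align*}
By Markov's inequality we can fix the hash functions so that
\begin{equation}\label{eq:good}
Z_1<\delta\rho^2/8\qquad\text{and}\qquad Z_2\le\rho/2.
\end{equation}

We claim that every top $I=(\ell,r)$ satisfies $\tM_I[v_\ell,v_r]>0$. For the root, this says that $g_L(a)$ leads from $v_0$ to the accept state $v_n$ for some $a$, which proves the lemma. We prove the claim by induction on the height of $I$. Let $C=(\ell',r')$ be the core of $I$.

\medskip\noindent\emph{The core.}
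We first show that
\begin{equation}\label{eq:core}
\tM_C[v_{\ell'},v_{r'}]\ge\delta.
\end{equation}
If $C$ is a single step, then $\tM_C=\bM_C$, and the entry is at least $1/2$ because the path has an edge there. If $C$ is branching, then its halves are tops of smaller height than $I$. By induction, each half has a symbol whose string connects the states of the path at the two ends of that half. The pair sought for the patch of $C$ therefore exists. All $\delta D$ symbols in its slot lead from $v_{\ell'}$ to $v_{r'}$, which gives \eqref{eq:core}.

\medskip\noindent\emph{From the core to the top.}
Let $C=C_0\subset C_1\subset\cdots\subset C_q=I$ be the dyadic intervals between $C$ and $I$. For $j\ge1$, let $t_j$ be the height of $C_j$, and let $J_j$ be the half of $C_j$ other than $C_{j-1}$. The interval $J_j$ is unmarked. Define $\bN_0:=\tM_C$, and
$$\bN_j:=\begin{cases}\tM_{J_j}\bN_{j-1}&\text{if $J_j$ is the left half of $C_j$,}\\ \bN_{j-1}\tM_{J_j}&\text{if $J_j$ is the right half of $C_j$.}\end{cases}$$
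Let $\kappa_j:=\prod_{i=1}^{j}(1-\mu_{t_i})$. We show by induction on $j$ that there is a nonnegative matrix $\bE_j$ with
\begin{equation}\label{eq:chain}
\tM_{C_j}\ge\kappa_j\bN_j-\bE_j\qquad\text{and}\qquad\norm{\bE_j}\le\sum_{i=1}^{j}\norm{\bS_{C_i}-\hM_{C_i}}.
\end{equation}
Take $\bE_0=0$. For $j\ge1$, suppose that $J_j$ is the right half; in the other case, multiply on the left instead. Let $\bE'$ be the matrix of absolute values of the entries of $\bS_{C_j}-\hM_{C_j}$. Using \eqref{eq:mixture} and the nonnegativity of $\bP_{C_j}$ and $\tM_{J_j}$, we get
$$\tM_{C_j}\ge(1-\mu_{t_j})\bS_{C_j}\ge(1-\mu_{t_j})\tM_{C_{j-1}}\tM_{J_j}-\bE'\ge\kappa_j\bN_j-\big(\bE_{j-1}\tM_{J_j}+\bE'\big).$$
Since $\tM_{J_j}$ is stochastic, $\bE_j:=\bE_{j-1}\tM_{J_j}+\bE'$ satisfies \eqref{eq:chain}.

Now write $\bN_q=\bX\,\tM_C\,\bY$. Here $\bX$ is the product, from left to right, of the matrices $\tM_{J_j}$ for those $J_j$ that partition the left gap, and $\bY$ is the corresponding product for the right gap. Replacing these stochastic factors by $\bM_{J_j}$ one at a time shows that $\norm{\bX-\bM_{\ell..\ell'}}\le Z_2$ and $\norm{\bY-\bM_{r'..r}}\le Z_2$. By Lemma~\ref{lemma:path} and \eqref{eq:good}, both $\bX[v_\ell,v_{\ell'}]$ and $\bY[v_{r'},v_r]$ are at least $\rho/2$. Also $\kappa_q\ge1/2$ by \eqref{eq:mu}, and $\norm{\bE_q}\le Z_1$. Combining these bounds with \eqref{eq:core} and \eqref{eq:chain},
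$$\tM_I[v_\ell,v_r]\ge\frac12\cdot\frac\rho2\cdot\delta\cdot\frac\rho2-Z_1>0.$$
This completes the induction.
\end{proof}

\subsection{Very narrow programs}
Lemma~\ref{lemma:main} assumes $L\le w^3$, since $D$ has to be large enough to absorb the errors of $L$ levels. In the remaining range we can afford $\poly(w)$ patches at a time, so we serve all states at once instead of following one path.

\begin{lemma}\label{lemma:narrow}
Let $\delta$ be the largest power of $2$ with $\delta\le1/(2w^2)$, let $D$ be the least power of $2$ with $D\ge4w^6/\delta^2$, and let $T:=L+w^3$. Then $G_{D,\delta,T}$ is a $0$-HSG for regular ROBPs of length $n$ and width $w$.
\end{lemma}
\begin{proof}
Suppose $\E[B]>0$, so that $v_0\in A_0$. Let $Q$ be the set of steps $i$ with $|A_{i-1}|>|A_i|$. By Lemma~\ref{lemma:support}, $|Q|<w$, and if $Q$ is empty then $B$ accepts every input. Assume that $Q$ is nonempty. For a dyadic interval $I=(\ell,r)$ of height $t$, define
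$$q_I:=\min_{u\in A_\ell}\ \Pr_{a\in[D]}\big[g_t(a)\text{ leads from $u$ into $A_r$}\big].$$
By Lemma~\ref{lemma:support}, $q_I=1$ for every unmarked $I$, whatever the rules are. Moreover, for $t\ge1$ and $u\in A_\ell$,
\begin{equation}\label{eq:pairs}
\Pr_{(b,c)\in[D]^2}\big[g_{t-1}(b)\circ g_{t-1}(c)\text{ leads from $u$ into $A_r$}\big]\ge q_{\IL}\,q_{\IR}.
\end{equation}

Call $t\in[L]$ a \emph{renewal height} if it is a multiple of $w^2$ or the height of a branching interval. There are at most $L/w^2+w$ of these. Let $t^*$ be the largest renewal height that is at most $t$, or $0$ if there is none, and let $\eta:=\delta/(2w^2)$. We choose $R_1,\ldots,R_L$ in order so that every marked interval $I$ of height $t$ satisfies
\begin{equation}\label{eq:renewal}
q_I\ge\delta-(t-t^*)\eta.
\end{equation}
Since $t-t^*<w^2$, this implies $q_I\ge\delta/2>0$. For $t=0$ we have $q_I\ge1/2\ge\delta$, because every state of $A_{i-1}$ has an edge into $A_i$. For $t\ge1$, consider the at most $w^2$ pairs $(I,u)$ in which $I=(\ell,r)$ is marked of height $t$ and $u\in A_\ell$.

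If $t$ is a renewal height, the right side of \eqref{eq:pairs} is positive for each such pair. For each $(I,u)$, give $R_t$ a patch that leads from $u$ into $A_r$, and choose $h_t$ arbitrarily. The patches fit because $w^2\le1/(2\delta)$, and they ensure $q_I\ge\delta$.

If $t$ is not a renewal height, we use no patches. Each marked $I$ of height $t$ has exactly one marked half $I'$, so the right side of \eqref{eq:pairs} equals $q_{I'}$. For a uniform $h_t\in\mathcal{H}$ and a fixed pair $(I,u)$, Chebyshev's inequality shows that the fraction of successful symbols is below $q_{I'}-\eta$ with probability at most $1/(4D\eta^2)\le1/(4w^2)$. By a union bound, some $h_t$ gives $q_I\ge q_{I'}-\eta$ for all marked $I$ of height $t$. This proves \eqref{eq:renewal}.

We have used at most $w^2(L/w^2+w)=T$ patches. Finally, $q_{(0,n)}>0$ means that some $g_L(a)$ leads from $v_0$ into $A_n=\Vacc$.
\end{proof}

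\subsection{Final HSG construction}
\begin{proof}[Proof of Theorem~\ref{thm:HSG}]
If $L>w^3$, use the generator of Lemma~\ref{lemma:narrow}. It has $D=w^{O(1)}$ and $T\le2L$, so by Lemma~\ref{lemma:seed} its seed length is $O(L\log(w))$.

If $L\le w^3$, let $\eps':=\max\{\eps,2^{-w}\}$. By Lemma~\ref{lemma:support}, $\E[B]>\eps$ implies $\E[B]>\eps'$, so we may use the generator of Lemma~\ref{lemma:main} with threshold $\eps'$. By Lemma~\ref{lemma:seed}, its seed length is
$$O\big((L+\log_w(1/\eps')+1)\log(w)\big)=O\big(\log(n)\log(w)+\min\{\log(1/\eps),w\}\big).$$
In both cases the generator is explicit.
\end{proof}

\section{Black-box Derandomization for Regular ROBPs}\label{sec:black-box}
In this section we prove Theorem~\ref{thm:black-box}. Reductions from black-box estimation to hitting were given by Cheng and Hoza \cite{CH22} and by Pyne, Raz and Zhan \cite{PRZ23} for general ROBPs, and by Pyne and Vadhan \cite{PV22} for permutation ROBPs. The reductions for general ROBPs require hitting sets for programs that need not be regular, so we cannot apply them. Instead we give a direct reduction that only needs to hit prefixes of $B$. It keeps a distribution small by repeated use of Carath\'eodory's theorem, in the manner of Koller and Megiddo \cite{KM94}.

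\begin{lemma}\label{lemma:estimate}
Let $H\subseteq\bits^n$ be the image of an $\eta$-HSG for regular ROBPs of length $n$ and width $w$. Given $H$ and oracle access to such a program $B$, a deterministic algorithm can estimate $\E[B]$ within $\pm nw\eta$, using $O(nw|H|)$ queries and time $\poly(n,w,|H|)$.
\end{lemma}
\begin{proof}
Let $H_i$ be the set of length-$i$ prefixes of strings in $H$. A state in layer $i$ is \emph{covered} if some string in $H_i$ leads to it from $v_0$. Whether an input visits a given state $u$ in layer $i$ is decided by a regular ROBP of width $w$: run $B$ for $i$ steps, keep the state unchanged afterwards, and accept at $u$. Hence each uncovered state is visited with probability at most $\eta$.

For $i=n,\ldots,0$, the algorithm computes a distribution $\nu_i$ on $\bits^{n-i}$ with support size at most $w+1$. The distribution $\nu_n$ is concentrated on the empty string. Given $\nu_{i+1}$, let $\nu_i'$ be the distribution of a uniform bit followed by a sample from $\nu_{i+1}$. Query $B(x\circ z)$ for every $x\in H_i$ and each of the at most $2w+2$ strings $z$ in the support of $\nu_i'$, and arrange the answers in a table with rows indexed by $x$. A row depends only on the state that $x$ leads to, so at most $w$ rows remain after deleting duplicates. By Carath\'eodory's theorem, the $\nu_i'$-average of the columns is a convex combination of at most $w+1$ affinely independent columns. Let $\nu_i$ be such a combination. Then
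\begin{equation}\label{eq:match}
\E_{z\sim\nu_i}[B(x\circ z)]=\E_{z\sim\nu_i'}[B(x\circ z)]
\end{equation}
for every $x\in H_i$, and therefore for every $x\in\bits^i$ that leads to a covered state. The algorithm outputs $\E_{z\sim\nu_0}[B(z)]$.

To bound the error, let $F_i$ be the expectation of $B(x\circ z)$ for a uniform $x\in\bits^i$ and an independent $z\sim\nu_i$. Then $F_n=\E[B]$, and $F_0$ is the output. Averaged over a uniform $x\in\bits^i$, the left side of \eqref{eq:match} is $F_i$ and the right side is $F_{i+1}$. Both sides lie in $[0,1]$, and they agree unless $x$ leads to an uncovered state. So $|F_i-F_{i+1}|\le w\eta$, and $|F_0-F_n|\le nw\eta$.

Each $\nu_i$ can be found in polynomial time as a basic feasible solution of a linear program. Its weights solve a nonsingular $0/1$ system of order at most $w+1$, whose right side consists of sums of weights of $\nu_i'$. By Cramer's rule, the common denominator of the weights grows by a factor of at most $2(w+1)!$ in each round. All numbers therefore have $\poly(n,w)$ bits.
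\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:black-box}]
Apply Lemma~\ref{lemma:estimate} to the generator of Theorem~\ref{thm:HSG} with threshold $\eta=\eps/(nw)$. Its seed length is $O(\log(n)\log(w)+\min\{\log(1/\eps),w\})$, because $\log(nw)=O(\log(n)\log(w))$. Since the generator is explicit, its image has size $n^{O(\log w)}\cdot\min\{1/\eps,2^w\}^{O(1)}$ and can be listed within a time bound of the same form. For $\eps=0$ the output is exactly $\E[B]$.
\end{proof}

\begin{thebibliography}{CHLTW23}

\bibitem[Arm98]{Arm98} R.~Armoni. On the derandomization of space-bounded computations. In \emph{RANDOM}, 1998.

\bibitem[BCG20]{BCG20} M.~Braverman, G.~Cohen and S.~Garg. Pseudorandom pseudo-distributions with near-optimal error for read-once branching programs. \emph{SIAM J. Comput.} 49(5), 2020.

\bibitem[BHPP22]{BHPP22} A.~Bogdanov, W.~M. Hoza, G.~Prakriya and E.~Pyne. Hitting sets for regular branching programs. In \emph{CCC}, 2022.

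\bibitem[BRRY14]{BRRY14} M.~Braverman, A.~Rao, R.~Raz and A.~Yehudayoff. Pseudorandom generators for regular branching programs. \emph{SIAM J. Comput.} 43(3), 2014.

\bibitem[CDG26]{CDG26} G.~Cohen, D.~Doron and N.~Goldgraber. A forward--backward weight analysis of INW for permutation branching programs. arXiv:2607.18168, 2026.

\bibitem[CDRST21]{CDRST21} G.~Cohen, D.~Doron, O.~Renard, O.~Sberlo and A.~Ta-Shma. Error reduction for weighted PRGs against read once branching programs. In \emph{CCC}, 2021.

\bibitem[CH22]{CH22} K.~Cheng and W.~M. Hoza. Hitting sets give two-sided derandomization of small space. \emph{Theory of Computing} 18, 2022.

\bibitem[CHLTW23]{CHLTW23} L.~Chen, W.~M. Hoza, X.~Lyu, A.~Tal and H.~Wu. Weighted pseudorandom generators via inverse analysis of random walks and shortcutting. In \emph{FOCS}, 2023.

\bibitem[CL20]{CL20} E.~Chattopadhyay and J.-J. Liao. Optimal error pseudodistributions for read-once branching programs. In \emph{CCC}, 2020.

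\bibitem[CL24]{CL24} E.~Chattopadhyay and J.-J. Liao. Recursive error reduction for regular branching programs. In \emph{ITCS}, 2024. arXiv:2309.04551.

\bibitem[CT25]{CT25} B.~Chen and A.~Ta-Shma. Better weighted pseudorandom generators against low weight read-once branching programs. ECCC TR25-067, 2025.

\bibitem[CW26a]{CW26a} K.~Cheng and R.~Wu. Weighted pseudorandom generators for read-once branching programs via weighted pseudorandom reductions. In \emph{SODA}, 2026. arXiv:2502.08272.

\bibitem[CW26b]{CW26b} K.~Cheng and R.~Wu. SC derandomization for regular ROBPs and models beyond BPL. arXiv:2609.23603, 2026.

\bibitem[Hoz21]{Hoz21} W.~M. Hoza. Better pseudodistributions and derandomization for space-bounded computation. In \emph{RANDOM}, 2021.

\bibitem[HZ20]{HZ20} W.~M. Hoza and D.~Zuckerman. Simple optimal hitting sets for small-success RL. \emph{SIAM J. Comput.} 49(4), 2020.

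\bibitem[KM94]{KM94} D.~Koller and N.~Megiddo. Constructing small sample spaces satisfying given constraints. \emph{SIAM J. Discrete Math.} 7(2), 1994.

\bibitem[LPV23]{LPV23} C.~H. Lee, E.~Pyne and S.~Vadhan. On the power of regular and permutation branching programs. In \emph{RANDOM}, 2023.

\bibitem[Nis92]{Nis92} N.~Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica} 12(4), 1992.

\bibitem[Ope26]{Ope26} OpenAI. Exact derandomization of logarithmic space: L = RL = BPL. Preprint, 2026.

\bibitem[PRZ23]{PRZ23} E.~Pyne, R.~Raz and W.~Zhan. Certified hardness vs.\ randomness for log-space. In \emph{FOCS}, 2023.

\bibitem[PV21]{PV21} E.~Pyne and S.~Vadhan. Pseudodistributions that beat all pseudorandom generators. In \emph{CCC}, 2021.

\bibitem[PV22]{PV22} E.~Pyne and S.~Vadhan. Deterministic approximation of random walks via queries in graphs of unbounded size. In \emph{SOSA}, 2022.

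\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lemma:weight-bound}}\label{appendix:weight}
\begin{proof}
Let $I=(\ell,r)$ and $y_i=\bM_{i..r}\,y$. For a list of $2w$ nonnegative numbers $\xi_1,\ldots,\xi_{2w}$, define the potential
$$\Psi:=\sum_{j<j'}\min\{\xi_j,\xi_{j'},\tau\},$$
which lies in $[0,2w^2\tau]$. Let $\Lambda_i$ be the list that contains each entry of $y_i$ twice. By regularity, $\Lambda_i$ is a rearrangement of the numbers $y_i[B_i(u,\sigma)]$ for $u\in[w]$ and $\sigma\in\bits$. So we can turn $\Lambda_i$ into $\Lambda_{i-1}$ in $w$ moves. The move for $u$ takes the two numbers $\alpha\le\beta$ indexed by $(u,0)$ and $(u,1)$, and replaces both by their mean $\omega=y_{i-1}[u]$.

Consider the effect of this move on $\Psi$. For any other number $\xi$ in the list, the function $\min\{\cdot,\xi,\tau\}$ is concave, so the sum of the two terms that pair $\xi$ with $\alpha$ and $\beta$ does not decrease. The term that pairs $\alpha$ with $\beta$ increases by $\min\{\omega,\tau\}-\min\{\alpha,\tau\}$. Again by concavity,
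$$\min\{\omega,\tau\}-\min\{\alpha,\tau\}\ge\min\{\beta,\tau\}-\min\{\omega,\tau\}\ge0.$$
These two differences are the contributions to $W_\tau(I,y)$ of the two edges that leave $u$ in step $i$. Hence the move increases $\Psi$ by at least half of their sum. Summing over all moves from $\Lambda_r$ to $\Lambda_\ell$ gives $W_\tau(I,y)/2\le2w^2\tau$.
\end{proof}

\section{The additive term is necessary}\label{appendix:lower}
We include the following standard observation for completeness.

\begin{lemma}
Let $k\le\min\{n,w-1\}$ be a positive integer with $2^{-k}>\eps$. Then every $\eps$-HSG for regular ROBPs of length $n$ and width $w$ has seed length at least $k$.
\end{lemma}
\begin{proof}
Fix $z\in\bits^k$. Consider the program that counts, modulo $w$, the positions $i\le k$ with $x_i=z_i$, and accepts if the count is $k$. Each transition is a cyclic shift or the identity, so the program is regular. Since $k<w$, it accepts exactly the inputs that begin with $z$, which have density $2^{-k}>\eps$. Thus every $z\in\bits^k$ is a prefix of some output of the generator.
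\end{proof}

For $\eps=0$ and $w\le n$, the seed length is therefore at least $w-1$. If also $w\ge\log(n)\log\log(n)$, then $\log(n)\log(w)=O(w)$. This gives the optimality claim in Corollary~\ref{cor:zero}.

\end{document}
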